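\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\size}{\operatorname{size}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\begin{document}

\title{The Bilinear Hilbert Transform at the $L^1$ Endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the bilinear Hilbert transform is not of weak type when one argument is only integrable, and that its principal value can diverge almost everywhere even if the other argument is continuous. We also obtain the optimal strong bounds at this endpoint: locally, it maps $L\log L\times L^\infty$ into $L^1$ and $L^\infty\times L^\infty$ into $\exp L$.
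\end{abstract}

\section{\bf Introduction}

Time-frequency analysis grew out of two problems. The first is Luzin's, on the pointwise convergence of Fourier series. It was solved by Carleson \cite{Ca}, reproved in \cite{Fe} and \cite{LT3}, and extended to quadratic and polynomial phases by Lie \cite{Li1,Li2}. The second is Calder\'on's, which asks for bounds on the bilinear Hilbert transform
$$H(f,g)(x):=\mathrm{p.v.}\int_\R f(x-t)g(x+t)\frac{dt}{t}$$
and, more generally, on
$$H^\beta(f,g)(x):=\mathrm{p.v.}\int_\R f(x+t)g(x+\beta t)\frac{dt}{t},\qquad \beta\neq0,1.$$
Note that $H$ is the case $\beta=-1$, up to sign. Lacey and Thiele \cite{LT1,LT2} gave the following answer.

\begin{theorem}\label{t0}
If $1<p,q\le\infty$, $\frac1r=\frac1p+\frac1q$ and $\frac23<r<\infty$, then $\|H^\beta(f,g)\|_r\lesssim_{p,q,\beta}\|f\|_p\|g\|_q$.
\end{theorem}

In both problems one wants to know what happens near $L^1$. For Fourier series, Kolmogorov \cite{Ko} showed that convergence fails in $L^1$, and convergence in $L\log L$ was recently announced in \cite{OA}. For $H$, to our knowledge, the case $p=1$ has remained undecided. A weak type bound there would contain the weak $(1,1)$ inequality for the Hilbert transform, and it is what bilinear Calder\'on--Zygmund theory would predict.

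The known estimates all lose logarithms. Bilyk and Grafakos \cite{BG} proved distributional inequalities which give the exponential integrability of the \emph{square root} of $|H(f,g)|$ for characteristic functions. By duality this corresponds to a local bound from $L(\log L)^2\times L^\infty$ into $L^1$. Weak type estimates near $L^1\times L^2$ were refined in \cite{CGMS} and \cite{DT}, and Di Plinio and Fragkos \cite{DF} showed that the norm from $L^p\times L^2$ into $L^{r,\infty}$ is $O(\frac1{p-1})$.

We settle both the weak and the strong type question. The first has a negative answer.

\begin{theorem}\label{t1}
There are $c,C>0$ such that for every large $A$ one can find $f$ supported in $[0,1]$ and $g$ supported in $[-1,2]$ with
$$\|f\|_1\le1,\qquad\|f\|_\infty\le A,\qquad\|g\|_\infty\le1$$
and
$$\big|\{x\in[0,1]:|H(f,g)(x)|\ge c\log\log A\}\big|\ge1-\frac{C}{(\log\log A)^{2}}.$$
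In particular, $H$ is not bounded from $L^1\times L^q$ into $L^{r,\infty}$ for any $q$ and $r$.
\end{theorem}

This gives an analogue of Kolmogorov's theorem. Let $H_\varepsilon$ denote the integral defining $H$, restricted to $|t|>\varepsilon$.

\begin{corollary}\label{c1}
Let $\Phi$ be a Young function with $\Phi(t)=o(t\log\log t)$ as $t\to\infty$, for instance $\Phi(t)=t$. There are $f\in L^\Phi([0,1])$ and a continuous compactly supported $g$ such that
$$\limsup_{\varepsilon\to0}|H_\varepsilon(f,g)(x)|=\infty\qquad\text{for almost every }x\in[0,1].$$
\end{corollary}

For strong bounds, on the other hand, $H^\beta$ behaves exactly like the Hilbert transform.

\begin{theorem}\label{t2}
Let $\beta\ne0,1$. There are $c,C>0$, depending only on $\beta$, such that for every bounded interval $I$ and all $f,g$ with $|f|,|g|\le\one_I$,
$$\frac1{|I|}\int_I\exp\big(c\,|H^\beta(f,g)|\big)\le C.$$
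\end{theorem}

\begin{corollary}\label{c2}
For functions supported in $I=[0,1]$, the operator $H^\beta$ extends to a bounded map $L\log L(I)\times L^\infty(I)\to L^1(I)$.
\end{corollary}

Neither the exponential class nor the power of the logarithm can be improved. To see this, take $g=\one_I$ and let $f$ be the indicator of an interval near the center of $I$. Near that center, $H^\beta(f,g)$ is a multiple of the Hilbert transform of $f$, up to $O(\|f\|_1)$.

The new point in Theorem \ref{t1} is that a digital quadratic phase, inserted as the second argument, makes the Hilbert transforms of many measures add up in absolute value. The use of point masses in arithmetic position goes back to \cite{Ko}. A $\log\log$ obstruction of similar flavor was found for Stein's purely quadratic operator in \cite{FKL}.

The new point in Theorem \ref{t2} is a John--Nirenberg iteration \cite{JN} in which intervals are replaced by level sets of functions in the Wiener algebra. The closest earlier result we know is Lie's $L\log L\to L^1$ bound for the lacunary Carleson operator \cite{Li3}. We borrow the tree selection from \cite{LT1,LT3} and chaining by jumps from \cite{Bo}. Our capacity is an outer measure in the spirit of \cite{DoT}. Nothing from \cite{OA} is used.

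\section{\bf Preliminaries and outline of the proofs}

Write $e(t)=e^{2\pi it}$ and $e_\xi(x)=e(\xi x)$, and put
$$\theta_1=\frac{\beta}{\beta-1},\qquad\theta_2=\frac1{1-\beta},\qquad\theta_3=1.$$
Thus $\theta_1+\theta_2=1$ and $\theta_1+\beta\theta_2=0$. Besides translations and dilations, our operator has the modulation symmetry
\begin{equation}\label{mod}
e_\xi\,H^\beta(f,g)=H^\beta(e_{\theta_1\xi}f,\,e_{\theta_2\xi}g).
\end{equation}
Unlike the operator in \cite{Li1}, it has no quadratic modulation symmetry. Each of these two facts is behind one of the theorems.

(A) Translating a quadratic phase multiplies it by a linear phase. We take for $g$ a product of $N$ digital analogues of such a phase, placed at separated scales. For $f_j$ we take a comb of point masses at the $j$-th scale, slightly displaced. The displacement produces a square wave having the same sign as the Hilbert transform of the comb. As a result, $g(2x)H(f_j,g)(x)$ is roughly a dilate of $|\cot\pi x|$. The average of $N$ nearly independent such dilates is typically of size $\log N$.

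(B) The John--Nirenberg argument restarts on the intervals where a partial sum over scales first becomes large. It does not apply directly to $H^\beta$, because the coarse scales still oscillate on small intervals. We restart instead on sets $\{|G|\ge1\}$, and we measure such a set by $\|G\|_2$ and $\|\widehat G\|_1$.

By \eqref{mod}, the product $G\cdot H^\beta(f,g)$ is a bilinear Hilbert transform of vector-valued functions. As long as the frequencies of $G$ stay separated, this product splits into pieces with controlled norms. Divided by a large constant, these pieces are new functions $G$ of smaller total cost. When the frequencies of $G$ merge, orthogonality lowers its local Wiener norm, and again the cost drops.

\section{\bf Notations}

We write $\|F\|_A:=\|\widehat F\|_1$. This norm is submultiplicative and dominates $\|F\|_\infty$. The distance from $u$ to $\Z$ is $\|u\|_\TT$. Implicit constants may depend on $\beta$.

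A dyadic interval $J$ has center $c_J$ and \emph{level} $k(J)$, where $|J|=2^{-k(J)}$. The dyadic interval of level $k$ containing $y$ is $J_k(y)$. Set
$$\langle F\rangle_J:=\Big(\frac1{|J|}\int_{3J}|F|^2\Big)^{1/2},\qquad w_J(x):=\Big(1+\frac{|x-c_J|^2}{|J|^2}\Big)^{-2}.$$
Let $M_2F:=(M|F|^2)^{1/2}$, where $M$ is the Hardy--Littlewood maximal operator. Then $\langle F\rangle_J\lesssim\inf_JM_2F$. The weak $(1,1)$ inequality for $M$ gives
\begin{equation}\label{kol}
\int_EM_2F\lesssim|E|^{1/2}\|F\|_2 .
\end{equation}

We fix smooth functions $\chi_J$, affine copies of one another, with $\one_J\le\chi_J\le\one_{3J}$. Thus $\|\chi_J\|_A\lesssim1$. By Cauchy--Schwarz and Plancherel, for every $\xi$,
\begin{equation}\label{beur}
\|\chi_JF\|_A\lesssim\langle F\rangle_J+|J|\,\langle(\bar e_\xi F)'\rangle_J .
\end{equation}

\section{\bf Discretization}

Choose $\rho_1\ne\rho_2$ and put $\rho_3=\theta_1\rho_1+\theta_2\rho_2$. These three numbers are distinct, and after scaling we may assume $|\rho_i-\rho_j|\ge2$ for $i\ne j$. Let $\phi$ be a Schwartz function with $\widehat\phi\ge0$, $\widehat\phi(0)>0$, and $\widehat\phi$ supported in $|\xi|\le\min_j|\theta_j|/10$. Define
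$$\phi^j_{k,z,\eta}(x):=2^{k/2}\phi(2^k(x-z))\,e\big(\theta_j(\eta+2^k\rho_j)(x-z)\big)$$
and
\begin{equation}\label{model}
\Delta_k(f_1,f_2):=2^{k/2}\iint\langle f_1,\phi^1_{k,z,\eta}\rangle\langle f_2,\phi^2_{k,z,\eta}\rangle\,\phi^3_{k,z,\eta}\,dz\,d\eta .
\end{equation}

Integrating in $z$, we see that $\Delta_k$ is the bilinear multiplier with symbol
$$2^{-k}\int\prod_{j=1}^3\widehat\phi\big(2^{-k}(\xi_j-\theta_j\eta)-\theta_j\rho_j\big)\,d\eta,\qquad\xi_3=\xi_1+\xi_2 .$$
This symbol is invariant under translation along $(\theta_1,\theta_2)$. It therefore equals $m(2^{-k}(\xi_1+\beta\xi_2))$, where $m\ge0$ is a nonzero smooth function with compact support on one side of the origin. Hence, for a Schwartz function $\psi$,
\begin{equation}\label{kernel}
\Delta_k(f_1,f_2)(y)=\int f_1(y+t)f_2(y+\beta t)\,2^k\psi(2^kt)\,dt .
\end{equation}
In particular, $\Delta_k$ also satisfies \eqref{mod}.

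Fix $f_1,f_2$ with $|f_1|,|f_2|\le1$, and write $\Delta_k=\Delta_k(f_1,f_2)$. Then $|\Delta_k|\le C_1:=\|\psi\|_1$. Fix also a last level $K$; no constant will depend on it. For dyadic $I$ with $k(I)\le K$, put
$$S_{k,k'}:=\sum_{k<l\le k'}\Delta_l,\qquad S_I^*:=\max_{k(I)\le k\le K}|S_{k(I),k}| .$$
We shall prove that
\begin{equation}\label{goal}
|\{y\in I:S^*_I(y)>t\}|\lesssim e^{-ct}|I|,\qquad t>0.
\end{equation}

This implies Theorem \ref{t2}. By affine invariance we may take $I=[0,1]$ there. By Theorem \ref{t0} and Fatou's lemma we may take $f_1,f_2$ smooth. The function $\int_0^1\sum_km(2^{-k-\tau}\zeta)\,d\tau$ is a multiple of the indicator of a half-line. So $H^\beta(f_1,f_2)$ is a linear combination of $f_1f_2$ and an average of sums $\sum_{k}\Delta_k$, conjugated by dilations with factors in $[1,2]$. The terms with $k\le0$ are $O(2^k)$ by \eqref{kernel}. The others are controlled by \eqref{goal} on two unit intervals, and the average is harmless by convexity of the exponential.

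\section{\bf Quantifying the size of a set}

\begin{definition}
A \emph{test} is a pair $(J,G)$, where $J$ is a dyadic interval, $G\in L^2(\R)$ and $\|G\|_A<\infty$. It \emph{covers} the point $(y,k)\in\R\times\Z$ if
$$y\in J,\qquad|G(y)|\ge1,\qquad k\ge k(J).$$
Its \emph{cost} is
$$\cost(J,G):=|J|^{1/2}\,\|G\|_2\,\|G\|_A^8 .$$
For dyadic $I$ and $Z\subset I\times\Z$, the \emph{capacity} $\Capa_I(Z)$ is the infimum of the total cost of a countable family of tests $(J,G)$, with $J\subset I$, that covers $Z$.
\end{definition}

\noindent{\bf Observation 1.} i) Capacity is countably subadditive. A test covering $(y,k)$ also covers $(y,k')$ for every $k'\ge k$.

ii) If $|G|\ge1$ somewhere, then $\|G\|_A\ge1$. Hence, by Cauchy--Schwarz,
\begin{equation}\label{meas}
|\{y\in J:|G(y)|\ge1\}|\le\cost(J,G).
\end{equation}

It is cheap to restart a test on a family of intervals of small total length.

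\begin{lemma}\label{l0}
Let $(I,G)$ be a test, and let $\J$ be a disjoint family of dyadic subintervals of $I$ with total length at most $\epsilon|I|$. Then
$$\Capa_I\{(y,k):|G(y)|\ge1,\ J_k(y)\subset J\text{ for some }J\in\J\}\lesssim\epsilon^{1/2}\cost(I,G).$$
\end{lemma}

\begin{proof}
Use the tests $(J,\chi_JG)$, $J\in\J$. Each costs $\lesssim\|G\|_A^8\int_JM_2G$. Now sum and apply \eqref{kol}.
\end{proof}

\section{\bf The preparation - main ingredients}

In this section $I=[0,1)$, and $0\le p\le q$ are integers.

\begin{definition}
Let $U=(U_l)_{p<l\le q}$ be functions with $\|U_l\|_A<\infty$, and put $U_{k,k'}=\sum_{k<l\le k'}U_l$. For $z\in I$ define
\begin{align*}
\V(U)(z)&:=\max_{p\le k_0<\dots<k_r\le q}\Big(\sum_{i=1}^r\big\|\chi_{J_{k_i}(z)}U_{k_{i-1},k_i}\big\|_A^3\Big)^{1/3},\\
\W(U)(z)&:=\max_{p\le k\le q}\langle U_{p,k}\rangle_{J_k(z)} .
\end{align*}
\end{definition}

\noindent{\bf Observation 2.} For each $z$, both quantities are seminorms in $U$, and both are $\lesssim\sum_l\|U_l\|_A$.

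\smallskip
Theorem \ref{t2} rests on two propositions, which are proved in Section \ref{tech}. The first contains all the time-frequency analysis.

\begin{proposition}\label{p1}
Let $|f_1|,|f_2|\le1$ be supported in $[-2-|\beta|,2+|\beta|]$, and let $a,\delta>0$. Suppose that $\|G\|_A\le a$, and that $\int_\omega|\widehat G|\le\delta$ for every dyadic interval $\omega$ of length $2^q$. Then there is a finite decomposition $G\Delta_l=\sum_{n\ge0}U^n_l$, for $p<l\le q$, such that
$$\int_I\V(U^n)\lesssim a,\qquad\int_I\W(U^n)\lesssim2^{-n}\sqrt{a\delta}.$$
\end{proposition}

\begin{proposition}\label{p2}
Let $U$ be as above and $v,w,t>0$. Call a dyadic $J\subset I$ with $p\le k(J)\le q$ \emph{good} if it contains a point at which $\V(U)\le v$ and $\W(U)\le w$. Then
$$\Capa_I\{(y,k):J_k(y)\text{ is good},\ |U_{p,k}(y)|>t\}\lesssim w\,v^8\,t^{-9}.$$
\end{proposition}

\section{\bf Proof of pointwise divergence}

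This section is independent of Sections 4--6.

\subsection{Building the functions}

Let $N$ be a large integer and set
$$s=\frac1{2N^2},\qquad Q=2N^5,\qquad\varrho=Q^{-N-2}.$$
Let $r$ be the $1$-periodic function equal to $1$ on $[0,\frac12)$ and to $-1$ on $[\frac12,1)$. Define
$$\gamma(u):=\begin{cases}1&\text{if }r(u)=1,\\ r(N^2u)&\text{if }r(u)=-1.\end{cases}$$
A translation by $s$ changes the sign of $r(N^2u)$. Therefore
\begin{equation}\label{shift}
\gamma(u-s)=r(u)\gamma(u)\qquad\text{whenever }\|2u\|_\TT>2s .
\end{equation}

For $1\le j\le N+1$ put
$$g_j(u):=\prod_{1\le i<j}\gamma(Q^iu),\qquad L_j:=2N^2Q^{j-1}.$$
The function $g_j$ takes the values $\pm1$ and is constant between consecutive points of $L_j^{-1}\Z$. We take $g:=g_{N+1}\one_{[-1,2]}$. For $1\le j\le N$ let
$$h_j(y):=g_j(y)g_j(2y)\one_{[0,1)}(y),\qquad Y_j:=Q^{-j}(\Z+s),$$
and define
$$f_j:=\frac1{Q^j}\sum_{y\in Y_j}\frac{h_j(y)}{\varrho}\one_{[y,y+\varrho]},\qquad f:=\frac1N\sum_{j=1}^Nf_j .$$
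Then $f$ is supported in $[0,1]$, $\|f\|_1\le1$ and $\|f\|_\infty\le Q^{N+2}$.

Call $x\in[0,1]$ \emph{admissible} if
$$\|4Q^jx\|_\TT>8s\quad(1\le j\le N),\qquad\|2L_jx\|_\TT>N^{-2}\quad(1\le j\le N+1).$$
The remaining points of $[0,1]$ have measure $O(1/N)$.

\subsection{Evaluating the transform}

Fix an admissible $x$. Then $\|Q^jx\|_\TT>2s$, so $x$ is at distance at least $sQ^{-j}$ from $Y_j$. In particular $f$ vanishes on $[x-\varrho,x+\varrho]$, and $H(f,g)(x)=H_\varrho(f,g)(x)$.

Every $y\in Y_j$ lies in $L_{N+1}^{-1}\Z$, while $2x$ is at distance more than $\varrho$ from this lattice. Hence $g(2x-y')=g(2x-y)$ for $y'\in[y,y+\varrho]$. Also
$$Q^{-j}\sum_{y\in Y_j}\frac{\varrho}{|x-y|^{2}}\lesssim\varrho\, Q^js^{-2}\lesssim1 .$$
Consequently
$$H(f_j,g)(x)=\frac1{Q^j}\sum_{y\in Y_j}\frac{h_j(y)\,g(2x-y)}{x-y}+O(1).$$

For $y\in Y_j$ we have $Q^jy\in\Z+s$, and $Q^iy\in\Z$ for $i>j$. So, by \eqref{shift}, for the points $y$ occurring in the sum,
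$$g(2x-y)=g_j(2x-y)\cdot r(2Q^jx)\,g_j(2x)\,g(2x).$$
With $\Gamma(y):=h_j(y)g_j(2x-y)$, we obtain
\begin{equation}\label{step1}
g(2x)H(f_j,g)(x)=r(2Q^jx)\,g_j(2x)\,\frac1{Q^j}\sum_{y\in Y_j}\frac{\Gamma(y)}{x-y}+O(1).
\end{equation}

The function $\Gamma$ is a compactly supported step function, and $\Gamma(x)=g_j(2x)$. Its jumps $z$ lie in $[0,1]$ and belong either to $(2L_j)^{-1}\Z$ or to $2x-L_j^{-1}\Z$. By admissibility,
$$\sum_z\frac1{|x-z|}\lesssim L_j(N^2+\log L_j)\lesssim N^2L_j= Q^j/N .$$

Write $\Gamma$ as the constant $\Gamma(x)$ plus bounded multiples of indicators of half-lines that start at the jumps and avoid $x$. Sum over $|y-x|\le R$ and let $R\to\infty$. The constant contributes $\Gamma(x)\pi\cot\pi(Q^jx-s)$ to the normalized sum, and $0$ to the corresponding principal value integral. On each half-line the kernel is monotone, so the sum and the integral differ by $O(Q^{-j}|x-z|^{-1})$. Thus
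\begin{equation}\label{step2}
\frac1{Q^j}\sum_{y\in Y_j}\frac{\Gamma(y)}{x-y}=g_j(2x)\,\pi\cot\pi(Q^jx-s)+E_j(x)+O(1),
\end{equation}
where $E_j:=H(h_j,g_j\one_{[-1,2]})$. By Theorem \ref{t0}, $\|E_j\|_2\lesssim1$.

If $2s<\|u\|_\TT<\frac14$, then $r(2u)$ has the sign of $\cot\pi(u-s)$. If $\|u\|_\TT\ge\frac14$, this cotangent is bounded. So for all $u$ with $\|u\|_\TT>2s$,
$$r(2u)\,\pi\cot\pi(u-s)\ge\frac1{2\|u\|_\TT}-C .$$
Combining this with \eqref{step1} and \eqref{step2} gives
\begin{equation}\label{lower}
g(2x)H(f,g)(x)\ge\frac1{2N}\sum_{j=1}^N\frac1{\|Q^jx\|_\TT}-\frac1N\sum_{j=1}^N|E_j(x)|-C .
\end{equation}

\subsection{Ending the proof}

Let $d_j\in\{0,\dots,Q-1\}$ be the $(j+1)$-th digit of $x$ in base $Q$. Then
$$\frac1{\|Q^jx\|_\TT}\ge X_j:=\min\Big(\sqrt N,\frac Q{d_j+1}\Big).$$
The variables $X_j$ are independent on $[0,1]$. They have mean at least $\frac12\log N-O(1)$ and variance at most $N$.

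By Chebyshev's inequality, outside a set of measure $O(\log^{-2}N)$ we have both
$$\frac1N\sum_jX_j\ge\frac14\log N\qquad\text{and}\qquad\frac1N\sum_j|E_j|\le\frac1{100}\log N.$$
By \eqref{lower}, $|H(f,g)|\ge\frac1{10}\log N$ on $[0,1]$ outside a set of measure $O(\log^{-2}N)$. Given $A$, choose the largest $N$ with $Q^{N+2}\le A$. Then $\log N$ is comparable to $\log\log A$, and Theorem \ref{t1} follows.\qed

\begin{proof}[Proof of Corollary \ref{c1}]
Let $X$ be the closure in $L^\Phi([0,1])$ of the Lipschitz functions supported in $[0,1]$. It contains all bounded functions. Let $Y=C([-1,2])$; values of $g$ outside $[-1,2]$ are irrelevant here. Put
$$O_n:=\Big\{(f,g)\in X\times Y:\big|\{x\in[0,1]:\sup_\varepsilon|H_\varepsilon(f,g)(x)|>n\}\big|>1-\frac1n\Big\}.$$
Since $|H_\varepsilon(f,g)|\le\varepsilon^{-1}\|f\|_1\|g\|_\infty$, every pair in $\bigcap_nO_n$ has the required property. The supremum may be taken over rational $\varepsilon$, so the same bound shows that $O_n$ is open. By Baire's theorem it suffices to prove that $O_n$ is dense.

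Fix Lipschitz $f_0,g_0$ and $\tau>0$, and take $f,g,\varrho$ as constructed above. By convexity of $\Phi$,
$$\|f\|_{L^\Phi}\le\mu:=\max(1,\Phi(A)/A)=o(\log\log A).$$
Expand $H_\varrho(f_0+\tau f/\mu,\ g_0+\tau g)$ into four terms.

In the three terms that involve $f_0$ or $g_0$, replace one Lipschitz factor by its value at $x$. This costs $O(1)$ and leaves a truncated Hilbert transform of a function with bounded $L^1$ norm. So these terms are bounded in $L^{1,\infty}([0,1])$, uniformly in $A$.

The fourth term has modulus at least $c\tau^2\mu^{-1}\log\log A$ outside a set of measure $o(1)$, and this quantity tends to infinity with $A$. Fix $A$ large, and replace $g$ by a continuous function of modulus at most $1$ that is sufficiently close to it in $L^1$. We obtain a point of $O_n$ within distance $O(\tau)$ of $(f_0,g_0)$.
\end{proof}

\section{\bf Proof of exponential integrability}

The main step is the following statement.

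\smallskip
\noindent{\bf Claim.} \emph{There is $\lambda=\lambda(\beta)$ such that, for every test $(I,G)$, the set
$$Z:=\{(y,k)\text{ covered by }(I,G):k\le K,\ |S_{k(I),k}(y)|>\lambda\}$$
satisfies $\Capa_I(Z)\le\frac14\cost(I,G)$.}

\subsection{Organizing the scales}

By translation and dilation, assume $I=[0,1)$. Restricting $f_1,f_2$ to $[-2-|\beta|,2+|\beta|]$ changes the sums $S_{0,k}$ by $O(1)$ on $I$, by \eqref{kernel}. So we may assume that they are supported there.

Put $a=\|G\|_A$ and $b=\|G\|_2$, so that $\cost(I,G)=ba^8$. We may assume $G\neq0$. The constants $\epsilon<1$ and $R,\Lambda>1$ will be chosen later. Let
$$\delta:=Rb^2/a .$$

Call a dyadic frequency interval $\omega$ \emph{heavy} if $\int_\omega|\widehat G|>\delta$. There are at most $a/\delta$ heavy intervals of each length. Let $\Omega_k$ be the union of those of length $2^k$. The sets $\Omega_k$ increase with $k$. Hence $\{0,\dots,K\}$ splits into at most $2/\epsilon$ \emph{periods} $[p,q]$ of consecutive levels such that
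$$\int_{\Omega_q\setminus\Omega_p}|\widehat G|\le\epsilon a .$$

Let $\lambda':=\epsilon\lambda/2-C_1$. If $(y,k)\in Z$, then $|S_{p,k'}(y)|>\lambda'$ for some period $[p,q]$ and some $k'\in[p,q]$ with $k'\le k$. By Observation 1, it suffices to estimate, for each period, the capacity of
$$Z_{p,q}:=\{(y,k)\in I\times[p,q]:|G(y)|\ge1,\ |S_{p,k}(y)|>\lambda'\}.$$

\subsection{Decomposing the test}

Write $G=G^1+G^2+G^3$ by restricting $\widehat G$ to $\Omega_p$, to $\Omega_q\setminus\Omega_p$ and to $\R\setminus\Omega_q$, respectively. At each point of $Z_{p,q}$, one of the three pieces has modulus at least $\frac13$.

\smallskip
\emph{Case 1: $|G^1(y)|\ge\frac13$.} Let $J$ run over the dyadic subintervals of $I$ of level $p$. For heavy $\omega$ of length $2^p$, let $G_\omega$ be the projection of $G$ onto the frequencies in $\omega$. By \eqref{beur} with $\xi\in\omega$ and Plancherel,
$$\sum_J|J|\,\|\chi_JG_\omega\|_A^2\lesssim\|G_\omega\|_2^2 .$$
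Two applications of Cauchy--Schwarz give
$$\sum_J|J|\,\|\chi_JG^1\|_A\lesssim\sum_\omega\|G_\omega\|_2\le(a/\delta)^{1/2}b=aR^{-1/2}.$$

The intervals with $\|\chi_JG^1\|_A>aR^{-1/4}$ therefore have total length $\lesssim R^{-1/4}$. By Lemma \ref{l0}, the points with $y$ in one of them have capacity $\lesssim R^{-1/8}ba^8$. For the other intervals we use the tests $(J,3\chi_JG^1)$. Their total cost is
$$\lesssim a^8R^{-2}\sum_J|J|^{1/2}\|\chi_JG^1\|_2\lesssim R^{-2}ba^8 .$$

\smallskip
\emph{Case 2: $|G^2(y)|\ge\frac13$.} These points are covered by the single test $(I,3G^2)$, whose cost is $\lesssim\epsilon^8ba^8$.

\smallskip
\emph{Case 3: $|G^3(y)|\ge\frac13$.} Proposition \ref{p1} applies to $G^3$ and gives $G^3\Delta_l=\sum_nU_l^n$. Note that $\sqrt{a\delta}=R^{1/2}b$. Put
$$v_n=\Lambda(n+1)^2a,\qquad w_n=\Lambda(n+1)^22^{-n}R^{1/2}b,\qquad t_n=\frac{\lambda'}{6(n+1)^2}.$$
The set
$$\mathcal E:=\bigcup_n\{z\in I:\V(U^n)(z)>v_n\text{ or }\W(U^n)(z)>w_n\}$$
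has measure $\lesssim\Lambda^{-1}$. Apply Lemma \ref{l0} to the maximal dyadic intervals contained in $\mathcal E$. It shows that the points with $J_k(y)\subset\mathcal E$ have capacity $\lesssim\Lambda^{-1/2}ba^8$.

At any other point of this case, $|G^3(y)S_{p,k}(y)|>\lambda'/3$. Hence $|U^n_{p,k}(y)|>t_n$ for some $n$. Moreover $J_k(y)$ contains a point outside $\mathcal E$. By Proposition \ref{p2}, these points have capacity
$$\lesssim\sum_nw_nv_n^8t_n^{-9}\lesssim\Lambda^9R^{1/2}(\lambda')^{-9}\,ba^8 .$$

\smallskip
Summing over the three cases and over the periods, we find
$$\Capa_I(Z)\lesssim\frac1\epsilon\Big(\epsilon^8+R^{-1/8}+\Lambda^{-1/2}+\Lambda^9R^{1/2}(\lambda')^{-9}\Big)\,ba^8 .$$
Choose $\epsilon$ small, then $R$ and $\Lambda$ large, and finally $\lambda$ large. This proves the Claim.

\subsection{Ending the proof}

Let $\lambda_1=\lambda+C_1$. We show by induction on $n\ge0$ that every test with $k(I)\le K$ satisfies
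\begin{equation}\label{iter}
|\{y\in I:|G(y)|\ge1,\ S_I^*(y)>n\lambda_1\}|\le2^{-n}\cost(I,G).
\end{equation}
For $n=0$ this is \eqref{meas}.

Let $n\ge1$. By the Claim, we can cover $Z$ by tests of total cost at most $\frac12\cost(I,G)$. Given $y$ in the set in \eqref{iter}, let $k$ be the first level with $|S_{k(I),k}(y)|>\lambda$. Then $(y,k)\in Z$, so it is covered by one of these tests $(J,G')$, and $k(I)\le k(J)\le k$.

All the sums $S_{k(I),l}(y)$ with $l\le k$ have modulus at most $\lambda_1$. Hence $S_I^*(y)\le\lambda_1+S_J^*(y)$, and so $S^*_J(y)>(n-1)\lambda_1$. Applying the induction hypothesis to each test and summing gives \eqref{iter}.

The choice $G=\chi_I$, whose cost is $\lesssim|I|$, now yields \eqref{goal}. This proves Theorem \ref{t2}.

For bounded $f,g,h$ supported in $I$, a change of variables gives
$$\int h\,H^\beta(f,g)=-\int f\,H^{1-\beta}(h,g).$$
Corollary \ref{c2} follows from Theorem \ref{t2} for $1-\beta$ and the duality between $L\log L$ and $\exp L$.\qed

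\section{\bf Some technicalities - the proofs of Propositions 1 and 2}\label{tech}

\noindent{\bf Proof of Proposition 1.}

\smallskip
Let $\mathcal H=L^2(d\xi)$, with the bilinear pairing $(u,u')=\int uu'$. Factor $\widehat G=u_1u_2$ with $|u_1|=|u_2|$, and define $\mathcal H$-valued functions by
$$\ff_j(x)(\xi):=u_j(\xi)\,e(\theta_j\xi x)f_j(x),\qquad j=1,2 .$$
Then $\|\ff_j(x)\|^2\le a$ and $\|\ff_j\|_2^2\lesssim a$. By \eqref{mod}, $G\Delta_k$ is given by \eqref{model} with $\ff_j$ in place of $f_j$, the two coefficients being multiplied through the pairing. By Plancherel, this integral converges absolutely in the norm $\|\cdot\|_A$.

Fix $(z_0,\eta_0)\in[0,1)^2$. A \emph{tile} is a pair $P=(I_P,\eta_P)$, where $I_P$ is dyadic of level $k(P)\in(p,q]$ and $\eta_P\in2^{k(P)}(\Z+\eta_0)$. Let $\phi_P^j$ be the packet $\phi^j_{k(P),z,\eta_P}$ with $z=\inf I_P+z_0|I_P|$. Its frequency support lies in $\theta_j\Omega^j_P$, where
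$$\Omega_P^j:=\eta_P+2^{k(P)}\big(\rho_j+[-\tfrac1{10},\tfrac1{10}]\big).$$
Put
$$a_P^j:=\langle\ff_j,\phi^j_P\rangle\in\mathcal H\quad(j=1,2),\qquad b_P:=|I_P|^{-1/2}(a_P^1,a_P^2).$$

The family $(G\Delta_l)_l$ is the average over $(z_0,\eta_0)$ of the families $\big(\sum_{k(P)=l}b_P\phi^3_P\big)_l$. It is therefore a limit, in $\|\cdot\|_A$, of convex combinations of such families with finitely many tiles. By Observation 2, convex combinations preserve the desired bounds, and a small enough error can be added to $U^0$. So it suffices to treat one finite set of tiles.

Let $C_0=10+\max_j|\rho_j|$. Splitting into $O(1)$ classes, we may assume that distinct scales $2^{k(P)}$ differ by a factor of at least $100C_0$.

\begin{definition}
A \emph{tree} with top $(J_T,\xi_T)$, where $J_T$ is dyadic, is a set $T$ of tiles with $I_P\subset J_T$ and $|I_P|\,|\eta_P-\xi_T|\le C_0$. Set
$$T^j_\pm:=\{P\in T:\pm(|I_P|(\eta_P-\xi_T)+\rho_j)\ge1\},\qquad T^j:=T^j_+\cup T^j_- .$$
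Given coefficients $a^j_P$ and a set of tiles $\PP$, let
$$\size_j(\PP):=\sup_{T\subset\PP}\Big(\frac1{|J_T|}\sum_{P\in T^j}\|a_P^j\|^2\Big)^{1/2},$$
the supremum being taken over all trees and tops.
\end{definition}

\noindent{\bf Observation 3.} i) Each interval carries $O(1)$ tiles of a tree $T$. Each tile of $T$ belongs to at least two of $T^1,T^2,T^3$, because $|\rho_i-\rho_j|\ge2$.

ii) A single tile is a tree with $T=T^j$ and $J_T=I_P$, for a suitable $\xi_T$. Hence $\|a^j_P\|\le\size_j(\PP)|I_P|^{1/2}$ for $P\in\PP$.

iii) If $I_P\subset J$, multiplying $\phi^j_P$ by $(1+i(x-c_J)/|J|)^2$ preserves its frequency support and, up to a constant, its decay. So in the orthogonality estimates below, if all the $I_P$ lie in $J$, we may replace $\|F\|_2^2$ by $\int\|F\|^2w_J$.

iv) For $P\in T^j$ of level $k$, the points of $\Omega^j_P$ are at distance between $\frac9{10}2^k$ and $2C_02^k$ from $\xi_T$. Thus distinct levels of $T^j$ are orthogonal. Schur's test at each level, together with iii), gives
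\begin{equation}\label{bessel}
\sum_{P\in T^j}|\langle F,\phi^j_P\rangle|^2\lesssim\int|F|^2w_{J_T}.
\end{equation}

\smallskip
The hypothesis on $\widehat G$ enters only through the next lemma.

\begin{lemma}\label{l1}
For $j=1,2$ and every set of tiles, $\size_j\lesssim\sqrt\delta$.
\end{lemma}

\begin{proof}
Fix a tree $T$. Its packets $\phi^j_P$ have frequencies within $O(2^q)$ of $\theta_j\xi_T$. Let $\Theta$ be a Schwartz function with $\widehat\Theta=1$ on a large fixed interval, and for $n\in\Z$ set
$$F_n(x):=\int f_j(x-2^{-q}t)\,\Theta(t)\,e\big(\theta_j(2^{-q}\xi_T-n)t\big)\,dt .$$
For $\xi\in[2^qn,2^q(n+1))$ and $P\in T$ we have
$$\langle e_{\theta_j\xi}f_j,\phi^j_P\rangle=\langle e_{\theta_j\xi}F_n,\phi^j_P\rangle .$$
Bessel's inequality on intervals of length $1/|\theta_j|$ and the decay of $\Theta$ give $\sum_n|F_n(x)|^2\lesssim1$. Now apply \eqref{bessel} for each $\xi$ and integrate against $|\widehat G(\xi)|\,d\xi$:
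$$\sum_{P\in T^j}\|a_P^j\|^2\lesssim\delta\sum_n\int|F_n|^2w_{J_T}\lesssim\delta|J_T|.\qedhere$$
\end{proof}

The next lemma is the selection argument of Lacey and Thiele. We include the proof because we need it for vector-valued functions.

\begin{lemma}\label{l2}
Let $F$ be an $L^2$ function with values in a Hilbert space, and let $a^j_P=\langle F,\phi^j_P\rangle$. If $\PP$ is finite and $\size_j(\PP)\le\sigma$, then one can remove from $\PP$ a family of trees with
$$\sum_T|J_T|\lesssim\sigma^{-2}\|F\|_2^2$$
so that the remaining set has $\size_j\le\sigma/2$.
\end{lemma}

\begin{proof}
We omit the index $j$ from $a_P$, $\phi_P$, $\Omega_P$ and $T_\pm$. Among the trees with $\sum_{T_+}\|a_P\|^2\ge\sigma^2|J_T|/8$, choose one with the largest $\xi_T$. Remove the maximal tree with that top, and repeat as long as possible. Then do the same with $T_-$ and the smallest $\xi_T$. What remains has size at most $\sigma/2$. By symmetry it suffices to estimate the first family.

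Let $P\in T_+$ and $P'\in T'_+$ belong to selected trees. We claim that
\begin{equation}\label{sep}
k(P')>k(P),\quad\operatorname{dist}(\Omega_P,\Omega_{P'})\le2^{k(P)}\quad\Longrightarrow\quad I_{P'}\cap J_T=\emptyset .
\end{equation}
Indeed, the center of $\Omega_{P'}$ is within $\frac152^{k(P')}$ of $\xi_T$, and it exceeds $\xi_{T'}$ by at least $2^{k(P')}$. So $\xi_T>\xi_{T'}$, and $T$ was selected first. Also $|I_{P'}|\,|\eta_{P'}-\xi_T|\le C_0$. Since $P'$ was not removed with $T$, we have $I_{P'}\not\subset J_T$. As $|I_{P'}|<|J_T|$, this proves \eqref{sep}.

Fix $P\in T_+$, and consider the tiles $P'$ of the selected sets $T'_+$ with $k(P')>k(P)$ and $\Omega_{P'}\cap\Omega_P\ne\emptyset$. Their intervals lie outside $J_T$, by \eqref{sep}. These intervals are also pairwise disjoint: two such tiles of the same level have the same $\eta$, and for different levels \eqref{sep} applies again. By Observation 3 ii) and the decay of the packets,
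$$\sum_{P'}\|a_P\|\,\|a_{P'}\|\,|\langle\phi_P,\phi_{P'}\rangle|\lesssim\sigma^2\int_{\R\setminus J_T}w_{I_P}.$$
The sum of the right side over $P\in T$ is $\lesssim\sigma^2|J_T|$.

Let $\Sigma=\sum_T\sum_{P\in T_+}\|a_P\|^2$, so that $\sigma^2\sum_T|J_T|\le8\Sigma$. Treating pairs of equal level by Schur's test, we get
$$\Big\|\sum_T\sum_{P\in T_+}a_P\phi_P\Big\|_2^2\lesssim\Sigma+\sigma^2\sum_T|J_T|\lesssim\Sigma .$$
Pairing this sum with $F$ gives $\Sigma\lesssim\|F\|_2\,\Sigma^{1/2}$, which proves the lemma.
\end{proof}

For a set of tiles $\PP$, let $U[\PP]$ be the family
$$U[\PP]_l:=\sum_{P\in\PP,\ k(P)=l}b_P\phi^3_P .$$

\begin{lemma}\label{l3}
If $\size_1(\PP),\size_2(\PP)\le\sigma$, then $\int_I\W(U[\PP])\lesssim\sigma\sqrt a$.
\end{lemma}

\begin{proof}
Write $U=U[\PP]$. Let $F$ be a scalar function with $\|F\|_2^2=a$, and put $a^3_P=\langle F,\phi^3_P\rangle$. On any tree, Observation 3 i), ii) and Cauchy--Schwarz give
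$$\sum_{P\in T}|b_P|\,|a^3_P|\lesssim|J_T|\prod_{j=1}^3\size_j(T).$$

Iterate Lemma \ref{l2} for $\ff_1$, $\ff_2$ and $F$. Apart from tiles that contribute nothing, this splits $\PP$ into sets indexed by $n\in\Z$. The $n$-th set has all three sizes at most $2^{-n}$, and is a union of trees with $\sum|J_T|\lesssim4^na$. Hence
$$|\langle U_{p,q},F\rangle|\lesssim\sum_n4^na\cdot2^{-n}\min(\sigma,2^{-n})^2\lesssim\sigma a ,$$
that is, $\|U_{p,q}\|_2\lesssim\sigma\sqrt a$.

Now restrict to the tiles with $I_P$ inside a dyadic interval $J'$. By Observation 3 iii), the same argument bounds their pairing with an arbitrary $F$ by
$$C\sigma\,(a|J'|)^{1/2}\Big(\int|F|^2w_{J'}\Big)^{1/2}.$$
Let $J$ have level $k\in[p,q]$, and take $F$ supported in $3J$. Summing over all $J'$ of level $k$ gives $\langle U_{k,q}\rangle_J\lesssim\sigma\sqrt a$. Since $U_{p,k}=U_{p,q}-U_{k,q}$, we conclude that
$$\W(U)\lesssim M_2U_{p,q}+\sigma\sqrt a .$$
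The lemma follows from \eqref{kol}.
\end{proof}

\begin{lemma}\label{l4}
If $T$ is a tree with $\size_1(T),\size_2(T)\le\sigma$, then $\int_I\V(U[T])\lesssim\sigma^2|J_T|$.
\end{lemma}

\begin{proof}
By Observation 3 i) and ii), we have $|b_P|\le\sigma^2|I_P|^{1/2}$ and
$$\sum_{P\in T^3}|b_P|^2\lesssim\sigma^4|J_T|,\qquad\sum_{P\in T\setminus T^3}|b_P|\,|I_P|^{1/2}\lesssim\sigma^2|J_T| .$$
We treat the sets $T'=T^3$ and $T'=T\setminus T^3$ separately. Write $U=U[T']$ and
$$\alpha_l(z):=\sum_{P\in T',\ k(P)=l}|b_P|\,|I_P|^{-1/2}w_{I_P}(z).$$

If $l\le k'$, then $|(\bar e_{\xi_T}U_l)'|\lesssim2^l\alpha_l(z)$ on $3J_{k'}(z)$. So \eqref{beur} gives
$$\|\chi_{J_{k'}(z)}U_{k,k'}\|_A\lesssim|U_{k,k'}(z)|+\sum_{k<l\le k'}2^{l-k'}\alpha_l(z).$$
Let $V^3(z)$ denote the $3$-variation of the sequence $k\mapsto U_{p,k}(z)$. We obtain
\begin{equation}\label{var}
\V(U)\lesssim V^3+\Big(\sum_l\alpha_l^2\Big)^{1/2}\lesssim\sum_l\alpha_l .
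\end{equation}

For $T'=T\setminus T^3$, the last expression has integral $\lesssim\sum_{T'}|b_P||I_P|^{1/2}\lesssim\sigma^2|J_T|$. For $T'=T^3$, its integral outside $J_T$ is
$$\lesssim\sigma^2\sum_{P\in T}\int_{\R\setminus J_T}w_{I_P}\lesssim\sigma^2|J_T| .$$

It remains to treat $T'=T^3$ on $J_T$. Put $F=\bar e_{\xi_T}U_{p,q}$ and $\Theta_k=2^k\Theta(2^k\cdot)$, where $\widehat\Theta$ is smooth, equals $1$ on $[-2C_0,2C_0]$ and vanishes outside $[-4C_0,4C_0]$. By Observation 3 iv), $\bar e_{\xi_T}U_{p,k}=\Theta_k*F$ at every level $k$ occurring in $T'$.

We now use L\'epingle's inequality in the form given in \cite[Section 3]{Bo}: for a Schwartz function $\Theta$, the $3$-variation of $k\mapsto\Theta_k*F$ has $L^2$ norm $\lesssim\|F\|_2$. Moreover,
$$\|F\|_2^2+\int\sum_l\alpha_l^2\lesssim\sum_{P\in T^3}|b_P|^2\lesssim\sigma^4|J_T| .$$
So the middle expression in \eqref{var} has $L^2$ norm $\lesssim\sigma^2|J_T|^{1/2}$. Cauchy--Schwarz on $J_T$ finishes the proof.
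\end{proof}

We can now conclude. By Lemma \ref{l1}, the initial set of tiles has $\size_1$ and $\size_2$ at most some $\sigma_0=C\sqrt\delta$. Put $\sigma_n=2^{-n}\sigma_0$ and iterate Lemma \ref{l2} for $\ff_1$ and $\ff_2$. The tiles with $b_P\ne0$ are split into finitely many sets $\PP_n$, $n\ge0$. Each $\PP_n$ has both sizes at most $\sigma_n$, and is a disjoint union of trees with $\sum|J_T|\lesssim\sigma_n^{-2}a$.

Take $U^n=U[\PP_n]$. Lemma \ref{l3} gives the bound for $\W$. Lemma \ref{l4} and the triangle inequality give the bound for $\V$.\qed

\bigskip
\noindent{\bf Proof of Proposition 2.}

\smallskip
Any ancestor of a good interval is good, provided its level is at least $p$. For good intervals $J\subset J'$ put
$$d(J',J):=\|\chi_JU_{k(J'),k(J)}\|_A .$$

We define families $\J_0\subset\J_1\subset\cdots$ of good intervals. Let $\J_0$ consist of those of level $p$. Given $\J_{i-1}$, we construct $\J_i$ from the coarse levels down. A good interval $J$ is included if $J\in\J_{i-1}$, or if $d(J^*,J)>2^{-i}v$, where $J^*$ is the smallest member of $\J_i$ strictly containing $J$.

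For good $J$, let $J^{(i)}$ be the smallest member of $\J_i$ containing $J$. Then
\begin{equation}\label{close}
d(J^{(i)},J)\le2^{-i}v .
\end{equation}
This holds by construction for $i\ge1$, and by the definition of $\V$ for $i=0$.

The members of any chain of good intervals share a point at which $\V(U)\le v$. So at most $8^i$ of them are added at stage $i$, and therefore
\begin{equation}\label{overlap}
\sum_{J\in\J_i}\one_J\lesssim8^i\,\one_I .
\end{equation}

Let $J=J_k(y)$ be good. By \eqref{close}, $U_{k(J^{(i)}),k}(y)\to0$ as $i\to\infty$. Hence
$$U_{p,k}(y)=\sum_{i\ge0}U_{k(J^{(i)}),\,k(J^{(i+1)})}(y).$$
If $|U_{p,k}(y)|>t$, then for some $i$ the $i$-th term exceeds $\tau_i:=2^{-i/10}t/20$ in modulus. Since $(J^{(i+1)})^{(i)}=J^{(i)}$, the set in the proposition is covered by the tests
$$\big(J,\ \tau_i^{-1}\chi_JU_{k(J^{(i)}),k(J)}\big),\qquad i\ge0,\quad J\in\J_{i+1}.$$

By \eqref{close}, the function in such a test has Wiener norm at most $2^{-i}v/\tau_i$. To estimate its $L^2$ norm, note that $\langle U_{p,k(J)}\rangle_J\le w$ for every good $J$. Writing $J'=J^{(i)}$, we get
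$$|J|^{1/2}\|\chi_JU_{k(J'),k(J)}\|_2\lesssim w|J|+\int_JM_2\big(\one_{3J'}U_{p,k(J')}\big).$$
By \eqref{kol}, the integral of this maximal function over the whole of $J'$ is $\lesssim w|J'|$. Using \eqref{overlap} for $\J_{i+1}$ and then for $\J_i$, we find that the sum of the left side over $J\in\J_{i+1}$ is $\lesssim64^iw$.

The total cost is therefore
$$\lesssim\sum_{i\ge0}64^iw\,(2^{-i}v)^8\,\tau_i^{-9}\lesssim wv^8t^{-9}\sum_{i\ge0}2^{-11i/10},$$
which completes the proof.\qed

\section{\bf Remarks}

1) In Theorem \ref{t1} we have $\|f\|_p\le A^{1-1/p}$. Taking $\log A=p/(p-1)$ shows that the norm of $H$ from $L^p\times L^q$ into $L^{r,\infty}$ grows at least like $\log\frac1{p-1}$ as $p\to1$. So some blow-up in the estimates of \cite{DT} and \cite{DF} is unavoidable.

2) We have not determined the largest Orlicz class for the weak type inequality. With $g\in L^\infty$, it holds locally on $L\log L$ and fails on every class with $\Phi(t)=o(t\log\log t)$. We expect the second scale to be the correct one, but we have no proof.

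3) Theorem \ref{t1} is proved here only for $\beta=-1$. Corollary \ref{c2} defines $H^\beta$ on $L\log L\times L^\infty$ by continuity. Almost everywhere existence of the principal value on that space would require a maximal version, which we do not prove.

\end{document}
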